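\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[The critical $\bar\partial$-problem and Besov corona data]{Centered kernels, the critical $\bar\partial$-problem, and the corona problem for Besov data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a smoothly bounded strictly pseudoconvex domain in $\C^n$, every $\db$-closed $(0,q)$-form in $L^{2n+2}$ has a primitive which is continuous up to the boundary. At this critical exponent, solutions were known to exist in $BMO$. We then prove the corona theorem for the algebras $H^\infty\cap B_p$ on the unit ball of $\C^n$, for every $1<p<\infty$, extending a theorem of Nicolau for the disc. We also solve the $H^\infty$ corona problem on the ball when all generators but one belong to $B_p$. The proofs adapt the cancellation behind Ars\'enio's trace-free Beurling--Ahlfors transform. Subtracting a holomorphic function from each piece of a solution leaves kernels which vanish on the diagonal and can be summed over all scales. Finally, we show that no linear solution operator maps the closed forms in $L^{2n+2}$ of the ball boundedly into $L^\infty$.
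\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The endpoint problem for the Cauchy--Riemann equations asks how little integrability a closed form may have while still admitting a bounded primitive. Let $D\subset\C^n$, with $n\geq2$, be a bounded strictly pseudoconvex domain with $C^\infty$ boundary, and consider
\begin{equation}\label{eq:dbar}
\db u=f\qquad\text{in }D,
\end{equation}
where $f$ is a $\db$-closed $(0,q)$-form and $1\leq q\leq n$. Krantz determined the gain of integrability for $q=1$. The following statement collects his result and its later refinements.

\begin{thm}[\cite{Ama13,Kra76}]\label{thm:known}
If $f\in L^p(D)$, then \eqref{eq:dbar} has a solution which belongs to $L^s(D)$, with $\frac1s=\frac1p-\frac1{2n+2}$, when $1<p<2n+2$; which belongs to $BMO(D)$ when $p=2n+2$; and which is H\"older continuous when $p>2n+2$.
\end{thm}

Below $2n+2$, bounded solutions need not exist. At $2n+2$, Theorem~\ref{thm:known} leaves their existence undecided. The weighted estimates of \cite{CD17} also stop at $BMO$ at their critical exponents. The question resembles the one answered by Bourgain and Brezis for the divergence equation and Hodge systems \cite{BB03,BB07}, where the standard solution is unbounded but another one is bounded.

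Sup-norm estimates are also the obstacle in the corona problem. Given $f_0,\ldots,f_M\in H^\infty(\B)$, where $\B$ is the unit ball of $\C^n$, with
\begin{equation}\label{eq:data}
\sigma=\inf_{\B}\sum_{j=0}^M|f_j|^2>0,
\end{equation}
one looks for bounded holomorphic solutions of
\begin{equation}\label{eq:bezout}
f_0g_0+\cdots+f_Mg_M=1.
\end{equation}
In the disc, this is Carleson's theorem \cite{Car62}. Nicolau \cite{Nic90} proved that \eqref{eq:bezout} can also be solved within $H^\infty\cap B_p$, where $B_p$ is the M\"obius invariant Besov space. The space $B_2$ is the Dirichlet space, and the elements of $H^\infty\cap B_p$ need not be continuous at the boundary.

For $n\geq2$, general data give solutions in $BMOA$ \cite{AC00}, and the Carleson measure condition used in the disc no longer gives bounded solutions of \eqref{eq:dbar} \cite{Ber87}. The problem for $H^\infty(\B)$ is listed as open in \cite{Xin26}. Costea, Sawyer, and Wick \cite{CSW11} proved the corona theorem for the multiplier algebras of the Dirichlet space, the Drury--Arveson space, and the Hilbert spaces between them. To our knowledge, Nicolau's theorem has not been extended to any dimension $n\geq2$.

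\medskip

We settle the endpoint problem and extend Nicolau's theorem to every dimension. Both results rest on an idea which Ars\'enio \cite{Ars26a} used for Hodge systems in $\mathbb R^n$. He subtracts a scalar multiple of the identity from the Hodge projection. The dyadic kernels of the remainder are odd under reflections, so they vanish at the origin and are absolutely summable over the scales. Duality then produces bounded solutions.

The domain $D$ has no such symmetries, but the subtraction can still be carried out. We write a solution of \eqref{eq:dbar} as $\sum_ik_iP_i$. Here $P_i$ is a holomorphic function which peaks near a point $w_i$ at depth $\delta_i$, and $k_i$ varies slowly at the scale $\delta_i$. Subtracting a constant $c_i$ from $k_i$ does not affect the equation. In the dual problem we are handed a measure $\nu$, and we take for $c_i$ the mean of $k_i$ with respect to $|P_i|d\nu$. The \emph{centered kernel} $k_i-c_i$ is then an average of $k_i(z)-k_i(z')$. This difference is odd under the reflection $(z,z')\mapsto(z',z)$, so it vanishes on the diagonal, and the scales can be summed.

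The outcome is the following counterpart of \cite[Corollary~4.3]{Ars26a}. The quasi-distance $d$, admissible sequences, and the functions $P_i$ are defined in Section~\ref{sec:prelim}.

\begin{thm}[Summable centering]\label{thm:centering}
Let $(w_i)$ be admissible, $1<p<\infty$, and $\gamma>0$. Let $\theta=(\theta_i)\in\ell^p$ be nonnegative, and let $k_i\in C(\overline D)$ satisfy $|k_i|\leq\theta_i$ and
\begin{equation}\label{eq:slow}
|k_i(z)-k_i(z')|\leq\theta_i\Big(\frac{d(z,z')}{\delta_i}\Big)^\gamma
\qquad\text{whenever }d(z,z')\leq\delta_i.
\end{equation}
Then there are constants $c_i\in\C$, with $|c_i|\leq\theta_i$, such that $\sum_i|k_i-c_i||P_i|$ converges uniformly on $\overline D$ and
\begin{equation*}
\Big\|\sum_i|k_i-c_i||P_i|\Big\|_{C(\overline D)}\lesssim\|\theta\|_{\ell^p}.
\end{equation*}
\end{thm}

We need this for large $p$, hence for dual exponents below $2$, which the multilinear expansions of \cite{Ars26a} do not reach. We reach them by weighting with local masses. This step is inspired by Stolyarov's control of concentrations \cite{Sto24}, which is also used in \cite{Ars26b}. The principle that endpoint estimates follow from excluding Dirac masses is due to Van Schaftingen \cite{VS13}. Bourgain--Brezis estimates for $\db_b$ on the Heisenberg group were proved by Wang and Yung \cite{WY14}.

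Our first application is the endpoint estimate, in every degree and for a full scale of critical weights. We write $\delta$ for a function comparable to the distance to $\partial D$.

\begin{thm}[Critical $\db$-estimate]\label{thm:dbar}
Let $1\leq q\leq n$ and $2n<p<\infty$. If $f$ is a $\db$-closed $(0,q)$-form on $D$ with
\begin{equation*}
\|f\|_{p,*}=\Big(\int_D|f|^p\delta^{\frac p2-n-1}dV\Big)^{\frac1p}<\infty,
\end{equation*}
then \eqref{eq:dbar} has a solution with coefficients in $C(\overline D)$ such that $\|u\|_{L^\infty}\lesssim\|f\|_{p,*}$. In particular, for $p=2n+2$,
\begin{equation*}
\|u\|_{L^\infty(D)}\lesssim\|f\|_{L^{2n+2}(D)}.
\end{equation*}
\end{thm}

The second application is the corona theorem. In its first part, $f_0$ is an arbitrary bounded holomorphic function.

\begin{thm}[Corona theorem for Besov data]\label{thm:corona}
Let $1<p<\infty$, and let $f_0,\ldots,f_M\in H^\infty(\B)$ satisfy \eqref{eq:data}.
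\begin{enumerate}
\item If $f_1,\ldots,f_M\in B_p$, then \eqref{eq:bezout} has a solution in $H^\infty(\B)$.
\item If also $f_0\in B_p$, then \eqref{eq:bezout} has a solution in $H^\infty(\B)\cap B_p$.
\end{enumerate}
Consequently, $\B$ is dense in the maximal ideal space of $H^\infty(\B)\cap B_p$.
\end{thm}

When $f_1,\ldots,f_M$ are the functions $z_j-a_j$, part (1) is the cluster value theorem of McDonald \cite{McD79}. Our proof uses Gelfand theory and gives no explicit bound on the $g_j$. It does not address the case of two or more arbitrary generators.

The last result explains why linear integral formulas do not give Theorem~\ref{thm:dbar}.

\begin{thm}[No linear solution operator]\label{thm:nonlinear}
There is no bounded linear map $\mathcal S$ from the $\db$-closed $(0,1)$-forms in $L^{2n+2}(\B)$ into $L^\infty(\B)$ such that $\db\mathcal Sf=f$.
\end{thm}

Section~\ref{sec:prelim} fixes the geometry and the function spaces. Section~\ref{sec:duality} turns the choice of the constants $c_i$ into a problem about measures, which is solved in Section~\ref{sec:centered}. Section~\ref{sec:dbar} proves Theorem~\ref{thm:dbar} and an invariant variant on the ball. Theorems~\ref{thm:corona} and~\ref{thm:nonlinear} are proved in Sections~\ref{sec:corona} and~\ref{sec:nonlinear}.

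\section{Preliminaries}\label{sec:prelim}

Constants implied by $\lesssim$ and $\sim$ may depend on $D$, the exponents, and the admissibility constant below. We write $a\cdot b=\sum a_jb_j$ and $\langle a,b\rangle=a\cdot\bar b$. Throughout, $m=n+2$.

\subsection{The support function}

We use the following standard consequence of Forn\ae ss's embedding theorem \cite{For76} and Hefer's lemma; see \cite{BA82}. There are a smooth defining function $\varrho$ for $D$ and a smooth map $H:\overline D\times\overline D\to\C^n$, holomorphic in its second variable, with $H(\zeta,\zeta)=\partial\varrho(\zeta)$, such that $\delta=-\varrho$ and
\begin{equation*}
v(\zeta,z)=\delta(\zeta)+H(\zeta,z)\cdot(\zeta-z)
\end{equation*}
satisfy
\begin{equation}\label{eq:support}
\operatorname{Re}v(\zeta,z)\gtrsim\delta(\zeta)+\delta(z)+|\zeta-z|^2.
\end{equation}
On $\B$, we take $\delta(z)=1-|z|^2$ and $v(\zeta,z)=1-\langle z,\zeta\rangle$. Set
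\begin{equation*}
d(\zeta,z)=|\zeta-z|^2+|\partial\varrho(\zeta)\cdot(\zeta-z)|+|\partial\varrho(z)\cdot(\zeta-z)|,
\qquad
B(z,t)=\{y\in\overline D:d(z,y)\leq t\}.
\end{equation*}
Taylor's formula gives
\begin{equation*}
d(\zeta,z)\lesssim d(\zeta,y)+d(y,z),
\qquad
|\delta(\zeta)-\delta(z)|\lesssim d(\zeta,z).
\end{equation*}

\begin{lem}\label{lem:v}
One has $|v(\zeta,z)|\sim\delta(\zeta)+d(\zeta,z)$. If $\zeta\in D$ and $t=d(z,z')\leq2\delta(\zeta)$, then $|v(\zeta,z')|\sim|v(\zeta,z)|$ and
\begin{equation*}
|v(\zeta,z)-v(\zeta,z')|\lesssim\big(t/\delta(\zeta)\big)^{\frac12}|v(\zeta,z)|.
\end{equation*}
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:support} and the expansion
\begin{equation*}
v(\zeta,z)=\delta(\zeta)+\partial\varrho(\zeta)\cdot(\zeta-z)+O(|\zeta-z|^2).
\end{equation*}
It implies the second claim. For the third, write
\begin{equation*}
v(\zeta,z)-v(\zeta,z')=H(\zeta,z)\cdot(z'-z)+\big(H(\zeta,z)-H(\zeta,z')\big)\cdot(\zeta-z').
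\end{equation*}
Since $H(\zeta,z)=\partial\varrho(z)+O(|\zeta-z|)$, this is $O(t+t^{1/2}|v(\zeta,z)|^{1/2})$. We conclude using $t\lesssim\delta(\zeta)\lesssim|v(\zeta,z)|$.
\end{proof}

\subsection{Admissible sequences and peak functions}

For a sequence $(w_i)$ in $D$, put $\delta_i=\delta(w_i)$ and $I_j=\{i:2^{-j-1}<\delta_i\leq2^{-j}\}$. We call the sequence \emph{admissible} if
\begin{equation*}
\#\{i\in I_j:d(w_i,z)\leq t\}\leq C(2^jt)^{n+1}
\qquad\text{for all $j\in\mathbb Z$, $z\in\overline D$, and $t\geq2^{-j}$}.
\end{equation*}
The peak functions are
\begin{equation*}
P_\zeta(z)=\Big(\frac{\delta(\zeta)}{v(\zeta,z)}\Big)^m,
\qquad
P_i=P_{w_i}.
\end{equation*}
They are holomorphic in $D$ and continuous on $\overline D$. By Lemma~\ref{lem:v},
\begin{equation}\label{eq:size}
|P_i(z)|\sim\big(1+d(w_i,z)/\delta_i\big)^{-m}.
\end{equation}
Summing over dyadic shells around $z$, and using $\delta_i+d(w_i,z)\gtrsim\delta(z)$, we find
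\begin{equation}\label{eq:layer}
\sum_{i\in I_j}|P_i(z)|\lesssim\min\{1,2^{-j}/\delta(z)\}.
\end{equation}
In particular, $\sum_i|P_i|$ converges locally uniformly in $D$. Hence $\sum_ic_iP_i$ is holomorphic for every bounded sequence $(c_i)$.

A \emph{Whitney partition} is obtained as follows. In each layer $\{2^{-j-1}<\delta\leq2^{-j}\}$, choose a maximal set of points $w_i$ with mutual $d$-distances at least $2^{-j}$. Then divide the layer into Borel cells $Q_i\subset B(w_i,2^{-j})$.

If $\delta_i$ is small, then $|\partial\varrho(w_i)|\sim1$. In suitable unitary coordinates, $B(w_i,t)$ then lies in a polydisc of radii $Ct,C\sqrt t,\ldots,C\sqrt t$. For $t=c\delta_i$, it also contains a polydisc of comparable radii. The remaining indices are finite in number. Comparing volumes, we see that $(w_i)$ is admissible. Moreover, every $Q_i$ lies in a polydisc of radii $C\delta_i,C\sqrt{\delta_i},\ldots,C\sqrt{\delta_i}$, and
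\begin{equation}\label{eq:cell}
\delta(\zeta)\sim\delta_i,
\qquad
|v(\zeta,z)|\sim|v(w_i,z)|\gtrsim\delta_i
\qquad(\zeta\in Q_i,\ z\in\overline D).
\end{equation}
The same comparison of volumes shows that a finite union of sequences in $\B$ which are separated in the Bergman metric is admissible.

\subsection{Besov spaces on the ball}

On $\B$, let $dV$ be the normalized volume and $d\tau=\delta^{-n-1}dV$ the invariant measure. Let $\varphi_\zeta$ be the usual involution exchanging $0$ and $\zeta$; see \cite[Section~2.2]{Rud80}. For $1<p<\infty$, a holomorphic function $f$ belongs to $B_p$ if $\delta^N|\nabla^Nf|\in L^p(\tau)$, where $N$ is an integer with $Np>n$. We use three facts from \cite[Chapter~6]{Zhu05}. The third goes back to Coifman and Rochberg \cite{CR80}.
\begin{enumerate}
\item[(B1)] The Banach space $B_p$ does not depend on $N$, and $B_p\subset B_s$ continuously for $p\leq s$.
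\item[(B2)] If $p>2n$ and $f\in B_p$, then $\zeta\mapsto|\nabla(f\circ\varphi_\zeta)(0)|$ belongs to $L^p(\tau)$.
\item[(B3)] There is a finite union $(w_i)$ of separated sequences such that $\lambda\mapsto\sum_i\lambda_iP_i$ maps $\ell^p$ boundedly onto $B_p$.
\end{enumerate}

\section{The duality principle}\label{sec:duality}

The constants in Theorem~\ref{thm:centering} have to work at all points simultaneously. The next proposition allows us to choose them after a measure has been fixed, one index at a time.

\begin{prop}[Duality principle]\label{prop:duality}
Let $J$ be a finite set of indices. Then
\begin{equation*}
\min_{|c_i|\leq\theta_i}\ \max_{z\in\overline D}\sum_{i\in J}|k_i(z)-c_i||P_i(z)|
=\max_\nu\sum_{i\in J}\min_{|c|\leq\theta_i}\int|k_i-c||P_i|d\nu,
\end{equation*}
where $\nu$ ranges over the probability measures on $\overline D$.
\end{prop}

\begin{proof}
The function $\sum_{i\in J}\int|k_i-c_i||P_i|d\nu$ is convex and continuous in $(c_i)$. It is affine and weak-star continuous in $\nu$. Both variables range over compact convex sets, so the minimax theorem \cite{Sio58} applies. For fixed $(c_i)$, the maximum over $\nu$ is attained at a Dirac mass.
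\end{proof}

\section{Centered kernels}\label{sec:centered}

We now bound the right-hand side of Proposition~\ref{prop:duality}. Throughout this section, $\nu$ is a probability measure on $\overline D$.

\subsection{The centering}

Define
\begin{equation*}
U_i=\int|P_i|d\nu,
\qquad
O_i=\frac1{U_i}\iint\min\Big\{1,\Big(\frac{d(z,z')}{\delta_i}\Big)^\gamma\Big\}|P_i(z)||P_i(z')|d\nu(z)d\nu(z').
\end{equation*}
Thus $U_i>0$ is the mass of $\nu$ seen from $w_i$, and $O_i\leq U_i$ measures how far this mass is from being a single atom.

The mean $c_i(\nu)=U_i^{-1}\int k_i|P_i|d\nu$ has modulus at most $\theta_i$, and
\begin{equation*}
k_i(z)-c_i(\nu)=\frac1{U_i}\int\big(k_i(z)-k_i(z')\big)|P_i(z')|d\nu(z').
\end{equation*}
By \eqref{eq:slow} and $|k_i|\leq\theta_i$, it follows that
\begin{equation}\label{eq:centered}
\int|k_i-c_i(\nu)||P_i|d\nu\leq2\theta_iO_i.
\end{equation}

\subsection{Cancellation on the diagonal}

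If $\nu$ is a Dirac mass on $\partial D$, then $U_i\sim1$ for infinitely many cells of a Whitney partition. So $(U_i)$ belongs to no $\ell^r$ with $r<\infty$. Centering removes this obstruction.

\begin{prop}[Endpoint cancellation]\label{prop:cancel}
For every $r>1$, one has $\sum_iO_i^r\lesssim1$, uniformly in $\nu$.
\end{prop}

\begin{proof}
We may assume $r\leq2$. We use $O_i^r\leq U_i^{r-1}O_i$ and the symmetry of the double integral. With $t=d(z,z')$, this gives
\begin{equation}\label{eq:Or}
O_i^r\leq2\iint_{d(w_i,z)\leq d(w_i,z')}U_i^{r-2}\min\{1,(t/\delta_i)^\gamma\}|P_i(z)||P_i(z')|d\nu(z)d\nu(z').
\end{equation}
The diagonal $t=0$ contributes nothing.

Fix $(z,z')$ in the domain of integration, with $t>0$. The quasi-triangle inequality gives $t\lesssim d(w_i,z')$. It also gives $d(w_i,y)\lesssim d(w_i,z')$ for every $y\in B(z,t)$. By \eqref{eq:size},
\begin{equation*}
|P_i(z')|\lesssim\min\{1,(\delta_i/t)^m\},
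\qquad
U_i\gtrsim|P_i(z')|\,\nu(B(z,t)).
\end{equation*}
Since $r-2\leq0<r-1$, we obtain
\begin{equation*}
U_i^{r-2}|P_i(z')|\lesssim\nu(B(z,t))^{r-2}\min\{1,(\delta_i/t)^{m(r-1)}\}.
\end{equation*}

We insert this in \eqref{eq:Or} and sum over $i$. By \eqref{eq:layer},
\begin{equation*}
\sum_i|P_i(z)|\min\Big\{\Big(\frac t{\delta_i}\Big)^\gamma,\Big(\frac{\delta_i}t\Big)^{m(r-1)}\Big\}
\lesssim\sum_{j\in\mathbb Z}\min\big\{(2^jt)^\gamma,(2^jt)^{-m(r-1)}\big\}\lesssim1.
\end{equation*}
This is the summation over scales of \cite[Lemma~4.2]{Ars26a}. The terms with $2^jt<1$ are summable because of the vanishing on the diagonal. We arrive at
\begin{equation*}
\sum_iO_i^r\lesssim\iint F_z(z')^{r-2}d\nu(z')d\nu(z),
\qquad
F_z(z')=\nu\big(B(z,d(z,z'))\big).
\end{equation*}

For fixed $z$, the set $\{F_z\leq s\}$ is an increasing union of balls of measure at most $s$. Hence $\nu\{F_z\leq s\}\leq s$. As $s\mapsto s^{r-2}$ is nonincreasing,
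\begin{equation*}
\int F_z^{r-2}d\nu\leq\int_0^1s^{r-2}ds=\frac1{r-1},
\end{equation*}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centering}]
Let $J$ be finite. By \eqref{eq:centered}, H\"older's inequality, and Proposition~\ref{prop:cancel} with $r=p'$, the right-hand side of Proposition~\ref{prop:duality} is at most $C\|\theta\|_{\ell^p(J)}$. We may therefore choose $|c_i|\leq\theta_i$, for $i\in J$, with
\begin{equation*}
\sum_{i\in J}|k_i-c_i||P_i|\lesssim\|\theta\|_{\ell^p(J)}
\qquad\text{on }\overline D.
\end{equation*}
Now split the indices into finite sets $J_0,J_1,\ldots$ with $\|\theta\|_{\ell^p(J_l)}\leq2^{-l}\|\theta\|_{\ell^p}$, and make this choice on each of them. The resulting series converges uniformly and obeys the stated bound.
\end{proof}

We will apply the theorem through the decomposition
\begin{equation}\label{eq:split}
\sum_ik_iP_i=h+b,
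\qquad
h=\sum_ic_iP_i,
\qquad
b=\sum_i(k_i-c_i)P_i.
\end{equation}
Here $h$ is holomorphic in $D$, while $b\in C(\overline D)$ and $\|b\|_{L^\infty}\lesssim\|\theta\|_{\ell^p}$.

\section{Endpoint estimates for the \texorpdfstring{$\db$}{dbar}-equation}\label{sec:dbar}

It remains to write solutions in the form $\sum_ik_iP_i$. In this section, $(Q_i,w_i)$ is a Whitney partition, $p>2n$, and $r=p'$. Since $r<\frac{2n}{2n-1}$, we can fix $\gamma\in(0,1)$ with
\begin{equation}\label{eq:gamma}
(2n-1+\gamma)r<2n,
\qquad\text{and hence}\qquad
(2n-3+\gamma)r<2n-2.
\end{equation}
If $\Gamma$ is smooth away from the origin and homogeneous of degree $-a<0$, then
\begin{equation}\label{eq:Gamma}
|\Gamma(x)-\Gamma(x')|\lesssim|x-x'|^\gamma\big(|x|^{-a-\gamma}+|x'|^{-a-\gamma}\big).
\end{equation}

\subsection{A weighted solution operator}

Let $\beta=\sum(\bar\zeta_j-\bar z_j)d\zeta_j$ and $\eta=\sum H_jd\zeta_j$. Berndtsson and Andersson \cite{BA82} showed that, for suitable constants $C_l$, the integral operator $T$ with kernel
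\begin{equation*}
\sum_{l=0}^{n-1}C_l\Big(\frac{\delta(\zeta)}{v(\zeta,z)}\Big)^{m+l}
\frac{\beta\wedge(\db\beta)^{n-1-l}\wedge\big(\db(\eta/\delta(\zeta))\big)^l}{|\zeta-z|^{2n-2l}}
\end{equation*}
satisfies $g=\db Tg+T\db g$ for compactly supported $(0,q)$-forms $g$ with $q\geq1$, under the usual sign conventions. The projection term is absent because $H$ is holomorphic in $z$.

Since $(\db\delta\wedge\eta)^2=0$, the form $\delta^{l+1}(\db(\eta/\delta))^l$ is smooth on $\overline D\times\overline D$. Each coefficient of $Tf$ is therefore a finite sum of terms
\begin{equation}\label{eq:term}
\int_Df_J(\zeta)\frac{\delta(\zeta)^{m-\kappa}a(\zeta,z)}{v(\zeta,z)^{m+l}}\Gamma(\zeta-z)dV(\zeta).
\end{equation}
Here $0\leq l\leq n-1$, $\kappa=\min\{l,1\}$, the function $f_J$ is a coefficient of $f$, the function $a$ is smooth on $\overline D\times\overline D$, and $\Gamma$ is smooth away from the origin and homogeneous of degree $-(2n-2l-1)$.

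If $f\in L^1(D)$ is closed, then
\begin{equation}\label{eq:solves}
\db Tf=f.
\end{equation}
Indeed, apply the homotopy formula to $\chi_\varepsilon f$, where the cutoff $\chi_\varepsilon$ equals one on $\{\delta\geq\varepsilon\}$ and $|\nabla\chi_\varepsilon|\lesssim1/\delta$. By \eqref{eq:term}, the error $T(\db\chi_\varepsilon\wedge f)$ is $O(\int_{\{\delta\leq\varepsilon\}}|f|dV)$ on compact subsets of $D$, so it tends to zero.

\subsection{The critical estimate}

We first integrate the singularity of the kernel over a cell.

\begin{lem}\label{lem:singular}
For $0\leq l\leq n-1$, $s\in\{0,\gamma\}$, and $z\in\overline D$,
\begin{equation*}
\delta_i^{-l-\kappa}\big\||\cdot-z|^{-(2n-2l-1+s)}\big\|_{L^r(Q_i)}
\lesssim\delta_i^{\frac12-\frac{n+1}p-\frac s2}.
\end{equation*}
\end{lem}

\begin{proof}
Put $e=2n-2l-1+s$. Let $e_1=0$ if $l\geq1$ and $e_1=e/n$ if $l=0$, and set $e_2=e-e_1$. By \eqref{eq:gamma}, $e_1r<2$ and $e_2r<2n-2$. In the coordinates $\zeta=(\zeta_1,\tilde\zeta)$ of the polydisc containing $Q_i$,
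\begin{equation*}
|\zeta-z|^{-e}\leq|\zeta_1-z_1|^{-e_1}|\tilde\zeta-\tilde z|^{-e_2}.
\end{equation*}
The $L^r(Q_i)$-norm is thus at most $C\delta_i^{(n+1)/r-e/2-e_1/2}$. Since $\kappa+e_1/2\leq1$, the left-hand side of the lemma is at most $C\delta_i^{(n+1)/r-n-1/2-s/2}$. This is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dbar}]
As $r<2$, H\"older's inequality shows that $f\in L^1(D)$, so \eqref{eq:solves} holds. Set
\begin{equation*}
\theta_i=\delta_i^{\frac12-\frac{n+1}p}\|f\|_{L^p(Q_i)},
\qquad\text{so that}\qquad
\|\theta\|_{\ell^p}\sim\|f\|_{p,*}.
\end{equation*}
The contribution of $Q_i$ to a term \eqref{eq:term} equals $k_iP_i$, where
\begin{equation*}
k_i(z)=\int_{Q_i}f_J(\zeta)A_i(\zeta,z)\Gamma(\zeta-z)dV(\zeta),
\qquad
A_i(\zeta,z)=\frac{\delta(\zeta)^{m-\kappa}\,v(w_i,z)^m}{\delta_i^m\,v(\zeta,z)^{m+l}}a(\zeta,z).
\end{equation*}
By \eqref{eq:cell}, $|A_i|\lesssim\delta_i^{-l-\kappa}$. H\"older's inequality and Lemma~\ref{lem:singular}, with $s=0$, give $|k_i|\lesssim\theta_i$.

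Next, let $t=d(z,z')\leq\delta_i$, so that $|z-z'|\leq t^{1/2}$. Lemma~\ref{lem:v}, applied at $\zeta$ and at $w_i$, gives
\begin{equation*}
|A_i(\zeta,z)-A_i(\zeta,z')|\lesssim\delta_i^{-l-\kappa}(t/\delta_i)^{\frac12}.
\end{equation*}
Combining this with \eqref{eq:Gamma} and both cases of Lemma~\ref{lem:singular}, we get
\begin{equation*}
|k_i(z)-k_i(z')|\lesssim\theta_i(t/\delta_i)^{\frac12}+\theta_i(t/\delta_i)^{\frac\gamma2}
\lesssim\theta_i(t/\delta_i)^{\frac\gamma2}.
\end{equation*}

Theorem~\ref{thm:centering} thus applies, with a constant multiple of $\theta$ and with exponent $\gamma/2$. We use \eqref{eq:split} for each of the finitely many terms \eqref{eq:term}. This gives $Tf=h+u$, where the $(0,q-1)$-form $h$ has holomorphic coefficients, and $u$ is continuous on $\overline D$ with $\|u\|_{L^\infty}\lesssim\|f\|_{p,*}$. Since $\db h=0$, we have $\db u=f$.
\end{proof}

\subsection{An invariant estimate on the ball}

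The corona problem leads to data whose normal component is larger than Theorem~\ref{thm:dbar} allows. For $\Phi\in C^1(\B)$, consider the invariant gradient
\begin{equation*}
\omega_\Phi(\zeta)=\Big(\frac{\partial(\Phi\circ\varphi_\zeta)}{\partial\bar z_j}(0)\Big)_{1\leq j\leq n}.
\end{equation*}

\begin{prop}[Invariant estimate]\label{prop:invariant}
Let $2n<p<\infty$, and let $\Phi\in C^1(\B)$ be bounded with $\omega_\Phi\in L^p(\tau)$. Then $\Phi=h+b$, where $h\in H^\infty(\B)$, $b\in C(\overline\B)$, and $\|b\|_{L^\infty}\lesssim\|\omega_\Phi\|_{L^p(\tau)}$.
\end{prop}

\begin{proof}
We begin by deriving a form of Charpentier's formula \cite{Cha80}. Define the polynomial $W$ by
\begin{equation*}
(1-s)^2W(s)=(n+1)\int_s^1t^{n-1}(1-t)dt,
\end{equation*}
and let $\bar R=\sum\bar y_j\partial/\partial\bar y_j$. If $\mathcal M(s)$ is the mean of a function $\Psi$ on the sphere $|y|^2=s$, then $s\mathcal M'(s)$ is the mean of $\bar R\Psi$ on that sphere. An integration by parts in $s$ gives
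\begin{equation*}
\Psi(0)=(n+1)\int_\B\Psi\,\delta^md\tau
-\int_\B\delta(y)\bar R\Psi(y)\frac{W(|y|^2)}{|y|^{2n}}\delta(y)^md\tau(y),
\end{equation*}
whenever the integrals converge absolutely.

Fix $z\in\B$. Take $\Psi(y)=\Phi(\varphi_z(y))(1-\langle y,z\rangle)^{-m}$ and substitute $y=\varphi_z(\zeta)$. The identities in \cite[Theorem~2.2.2]{Rud80} give
\begin{equation*}
\delta(y)^m(1-\langle y,z\rangle)^{-m}=P_\zeta(z),
\qquad
D\varphi_y(y)y=-y/\delta(y).
\end{equation*}
The automorphism $\varphi_\zeta\circ\varphi_z$ sends $y$ to $0$, and it sends $0$ to $x=\varphi_\zeta(z)$. It therefore equals $U\varphi_y$ for a unitary map $U$ with $Uy=x$. By the chain rule,
\begin{equation*}
\delta(y)\bar R(\Phi\circ\varphi_z)(y)=-\omega_\Phi(\zeta)\cdot\bar x.
\end{equation*}
With $\Gamma(x)=W(|x|^2)|x|^{-2n}\bar x$, we obtain
\begin{equation}\label{eq:charpentier}
\Phi(z)=(n+1)\int_\B P_\zeta(z)\Phi(\zeta)d\tau(\zeta)
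+\int_\B P_\zeta(z)\,\omega_\Phi(\zeta)\cdot\Gamma(\varphi_\zeta(z))d\tau(\zeta).
\end{equation}
The first integral converges absolutely and is holomorphic in $z$. The second converges absolutely by the estimates below and \eqref{eq:layer}. It equals $\sum_ik_iP_i$, where
\begin{equation*}
k_i(z)=\int_{Q_i}\frac{P_\zeta(z)}{P_i(z)}\,\omega_\Phi(\zeta)\cdot\Gamma(\varphi_\zeta(z))d\tau(\zeta).
\end{equation*}

Put $\theta_i=\|\omega_\Phi\|_{L^p(Q_i,\tau)}$. We have $\tau(Q_i)\lesssim1$, and $|\varphi_\zeta(z)|=|\varphi_z(\zeta)|$ for $z\in\B$. The invariance of $\tau$ therefore gives
\begin{equation}\label{eq:invariant-singular}
\int_{Q_i}|\varphi_\zeta(z)|^{-e}d\tau(\zeta)\lesssim1
\qquad(0\leq e<2n,\ z\in\overline\B).
\end{equation}
Together with \eqref{eq:cell} and \eqref{eq:gamma}, this yields $|k_i|\lesssim\theta_i$.

Let now $\zeta\in Q_i$ and $t=d(z,z')\leq\delta_i$. By Lemma~\ref{lem:v}, the ratio $P_\zeta/P_i$ changes by $O((t/\delta_i)^{1/2})$ between $z$ and $z'$. The same is true of $\varphi_\zeta$. This is clear if $|\zeta|\leq\frac12$. Otherwise, let $\pi$ be the orthogonal projection onto $\C\zeta$, and recall that
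\begin{equation*}
\varphi_\zeta(z)=\frac{\zeta-\pi z-\delta(\zeta)^{1/2}(z-\pi z)}{v(\zeta,z)}.
\end{equation*}
Since $|\pi(z-z')|\leq2|v(\zeta,z)-v(\zeta,z')|$ and $|\varphi_\zeta|\leq1$, we find
\begin{equation*}
|\varphi_\zeta(z)-\varphi_\zeta(z')|
\lesssim\frac{|v(\zeta,z)-v(\zeta,z')|+\delta_i^{1/2}t^{1/2}}{|v(\zeta,z)|}
\lesssim(t/\delta_i)^{\frac12}.
\end{equation*}
Our function $\Gamma$ satisfies \eqref{eq:Gamma} on $\overline\B$ with $a=2n-1$. Hence \eqref{eq:invariant-singular} and \eqref{eq:gamma} give $|k_i(z)-k_i(z')|\lesssim\theta_i(t/\delta_i)^{\gamma/2}$.

Applying \eqref{eq:split} in \eqref{eq:charpentier}, we obtain $\Phi=h+b$ with $h$ holomorphic and $b$ as required. Finally, $h=\Phi-b$ is bounded.
\end{proof}

\section{Consequences for the corona problem}\label{sec:corona}

The continuity of $b$ in \eqref{eq:split} allows us to solve \eqref{eq:bezout} approximately near each boundary point. Gelfand theory then gives a global solution. Such localizations are classical in the study of $H^\infty+C$ and of bounded analytic functions of vanishing mean oscillation; see \cite{McD79,SW83}.

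\subsection{Conjugates of Besov functions}

In the disc, the next statement follows from the work of Peller and Khrushchev on best approximation \cite{PK82}.

\begin{prop}\label{prop:conjugate}
Let $1<p<\infty$ and $f\in B_p$. Then $\bar f=h+b$, where $h\in B_p$, $b\in C(\overline\B)$, and
\begin{equation*}
\|h\|_{B_p}+\|b\|_{L^\infty}\lesssim\|f\|_{B_p}.
\end{equation*}
\end{prop}

\begin{proof}
By (B3), $f=\sum_i\lambda_iP_i$ for an admissible sequence, with $\|\lambda\|_{\ell^p}\lesssim\|f\|_{B_p}$. Thus $\bar f=\sum_ik_iP_i$, where $k_i=\bar\lambda_i\overline{P_i}/P_i$. By Lemma~\ref{lem:v}, the hypotheses of Theorem~\ref{thm:centering} hold with $\theta_i=C|\lambda_i|$ and $\gamma=\frac12$. In \eqref{eq:split}, the coefficients of $h$ satisfy $|c_i|\leq\theta_i$. Hence (B3) also gives the bound on $h$.
\end{proof}

\subsection{Localization at the boundary}

Let $\mathcal A$ denote either $H^\infty(\B)$ or $H^\infty(\B)\cap B_p$. We verify two standard properties.

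\begin{lem}\label{lem:algebra}
The space $\mathcal A$ is a Banach algebra, and every $f\in\mathcal A$ with $\inf|f|>0$ is invertible in $\mathcal A$. If $f\in\mathcal A$ and $a\in\B$, then $f-f(a)=\sum_j(z_j-a_j)F_j$ with $F_j\in\mathcal A$.
\end{lem}

\begin{proof}
The first sentence is clear for $H^\infty$. Fix $N$ with $Np>n$. By (B1), every $f\in B_p$ satisfies $\delta^l|\nabla^lf|\in L^{pN/l}(\tau)$ for $1\leq l\leq N$. By H\"older's inequality, a product of such expressions whose orders add up to $N$ lies in $L^p(\tau)$. The Leibniz and chain rules now handle products and reciprocals.

For the second sentence, we use Leibenson's solution
\begin{equation*}
F_j(z)=\int_0^1\partial_jf(a+t(z-a))dt;
\end{equation*}
see \cite[Section~6.6]{Rud80}. Constants may depend on $a$. For $z$ near $\partial\B$, the space $\C^n$ is the direct sum of $\C(z-a)$ and $z^\perp$, with uniformly bounded projections. The derivative of $f$ along $z-a$ integrates to $f(z)-f(a)$. Along a unit vector of $z^\perp$, the ball contains a disc of radius $c\sqrt{1-t}$ centered at $a+t(z-a)$, so the derivative is $O((1-t)^{-1/2})$. Hence $F_j$ is bounded.

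Suppose in addition that $f\in B_p$. We have
\begin{equation*}
|\nabla^NF_j(z)|\lesssim\int_0^1|\nabla^{N+1}f|(a+t(z-a))dt,
\end{equation*}
and $\delta^{N+1}|\nabla^{N+1}f|\in L^p(\tau)$ by (B1). Since $Np-n-1>-1$, Hardy's inequality on the rays issuing from $a$ gives $\delta^N|\nabla^NF_j|\in L^p(\tau)$.
\end{proof}

\begin{lem}[Localization]\label{lem:local}
Let $f_0,\ldots,f_M\in\mathcal A$ have no common zero in $\B$. Suppose that, for every $a\in\partial\B$, there are $g_0^a,\ldots,g_M^a\in\mathcal A$ with
\begin{equation*}
\limsup_{z\to a}\Big|1-\sum_jf_j(z)g_j^a(z)\Big|<1.
\end{equation*}
Then \eqref{eq:bezout} has a solution in $\mathcal A$.
\end{lem}

\begin{proof}
Otherwise, some character $\chi$ of $\mathcal A$ annihilates every $f_j$. By Lemma~\ref{lem:algebra}, $|\chi(g)|\leq\|g\|_{L^\infty}$ for all $g\in\mathcal A$. Testing on linear functions, we see that $a=(\chi(z_1),\ldots,\chi(z_n))$ lies in $\overline\B$.

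If $a\in\B$, then Lemma~\ref{lem:algebra} gives $f_j(a)=\chi(f_j)=0$ for all $j$, which is excluded. If $a\in\partial\B$, then $\psi=\frac12(1+\langle z,a\rangle)$ peaks at $a$ and $\chi(\psi)=1$. With $g=1-\sum_jf_jg_j^a$, we find
\begin{equation*}
1=|\chi(g\psi^l)|\leq\|g\psi^l\|_{L^\infty}
\qquad\text{for every }l\geq1.
\end{equation*}
Letting $l\to\infty$ gives $1\leq\limsup_{z\to a}|g(z)|$, a contradiction.
\end{proof}

\subsection{The B\'ezout equation}

\begin{proof}[Proof of Theorem~\ref{thm:corona}]
We start with (1). By (B1), we may assume $p>2n$. Let $f=(f_1,\ldots,f_M)$. Choose a smooth function $\chi_0$ equal to one on $[0,\sigma/4]$ and to zero on $[\sigma/2,\infty)$, and put
\begin{equation*}
\Phi_0=\frac{\chi_0(|f|^2)}{f_0},
\qquad
\Phi_j=\big(1-\chi_0(|f|^2)\big)\frac{\bar f_j}{|f|^2}
\quad(1\leq j\leq M).
\end{equation*}
By \eqref{eq:data}, these functions are smooth and bounded, and $\sum_jf_j\Phi_j=1$. Since $f_0$ is holomorphic, its derivatives do not appear in $\db\Phi_0$. Thus, for every $j$,
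\begin{equation*}
|\omega_{\Phi_j}(\zeta)|\leq C_{f,\sigma}|\nabla(f\circ\varphi_\zeta)(0)|,
\end{equation*}
and the right-hand side belongs to $L^p(\tau)$ by (B2).

Proposition~\ref{prop:invariant} gives $\Phi_j=h_j+b_j$ with $h_j\in H^\infty$ and $b_j\in C(\overline\B)$. For $a\in\partial\B$, set $g_j^a=h_j+b_j(a)$. Then
\begin{equation*}
1-\sum_jf_jg_j^a=\sum_jf_j\big(b_j-b_j(a)\big)\longrightarrow0
\qquad\text{as }z\to a.
\end{equation*}
Lemma~\ref{lem:local}, with $\mathcal A=H^\infty$, proves (1).

For (2), let $\mathcal A=H^\infty\cap B_p$. Proposition~\ref{prop:conjugate} gives $\bar f_j=h_j+b_j$ for $0\leq j\leq M$. Here $h_j=\bar f_j-b_j$ is bounded, so $h_j\in\mathcal A$. Let $L=\sup\sum_j|f_j|^2$ and $g_j^a=(h_j+b_j(a))/L$. Then
\begin{equation*}
\limsup_{z\to a}\Big|1-\sum_jf_jg_j^a\Big|
=\limsup_{z\to a}\Big(1-\frac1L\sum_j|f_j|^2\Big)\leq1-\frac\sigma L.
\end{equation*}
Lemma~\ref{lem:local} proves (2). The density of $\B$ in the maximal ideal space is the usual reformulation of (2).
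\end{proof}

\section{The nonlinearity of bounded solutions}\label{sec:nonlinear}

In Theorem~\ref{thm:centering}, each constant $c_i$ is chosen with knowledge of all the other pieces. We now show that this interaction cannot be avoided. The corresponding facts for the divergence equation and Hodge systems are in \cite{BB03,BB07,Ars26a}.

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Let $p=2n+2$ and $r=p'$, and take a Whitney partition of $\B$. Choose unit vectors $e_i\perp w_i$, and set
\begin{equation*}
G_i(z)=\delta_i^{-\frac12}\overline{\langle z,e_i\rangle}P_i(z),
\qquad
f_i=\db G_i.
\end{equation*}
Then $|f_i|\sim\delta_i^{-1/2}|P_i|$. With $\varepsilon=\frac1{2(p-1)}$, estimate \eqref{eq:layer} gives $\sum_i\delta_i^{-\varepsilon}|P_i|\lesssim\delta^{-\varepsilon}$. By H\"older's inequality, every finitely supported sequence $\lambda$ satisfies
\begin{equation*}
\Big|\sum_i\lambda_if_i\Big|^p\lesssim\delta^{-\frac12}\sum_i|\lambda_i|^p\delta_i^{-n-\frac12}|P_i|.
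\end{equation*}
Moreover, $\int_\B|P_i|\delta^{-1/2}dV\lesssim\delta_i^{n+1/2}$ by \cite[Proposition~1.4.10]{Rud80}. Hence $\|\sum_i\lambda_if_i\|_{L^p}\lesssim\|\lambda\|_{\ell^p}$.

Suppose that $\mathcal S$ exists, and let $u_i=\mathcal Sf_i$. The function $u_i-G_i$ is holomorphic, so $u_i$ is continuous in $\B$. Linearity gives $|\sum_i\lambda_iu_i(z)|\lesssim\|\lambda\|_{\ell^p}$ at every point, that is,
\begin{equation}\label{eq:linear}
\sum_i|u_i(z)|^r\lesssim1
\qquad(z\in\B).
\end{equation}

Let $U_t$ be the unitary map which multiplies $e_i$ by $e^{\sqrt{-1}\,t}$ and fixes $e_i^\perp$. As a function of $t$, the composition $G_i\circ U_t$ has the single frequency $-1$. A holomorphic function composed with $U_t$ has only nonnegative frequencies. Thus
\begin{equation*}
G_i=\frac1{2\pi}\int_0^{2\pi}e^{\sqrt{-1}\,t}\,u_i\circ U_t\,dt.
\end{equation*}
On every sphere $|z|=\rho<1$, the $L^r$-norm of $G_i$ is therefore at most that of $u_i$. Integrating \eqref{eq:linear} and letting $\rho\to1$, we obtain
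\begin{equation*}
\sum_i\int_{\partial\B}|G_i|^rdS\lesssim1.
\end{equation*}

On the other hand, $|G_i|\gtrsim1$ on the set where $|1-\langle z,w_i\rangle|\leq C\delta_i$ and $|\langle z,e_i\rangle|\geq c\sqrt{\delta_i}$. This subset of $\partial\B$ has measure at least $c\delta_i^n$. The $j$th layer has volume comparable to $2^{-j}$, and each of its cells has volume at most $C2^{-j(n+1)}$. So the layer contains at least $c2^{jn}$ cells. Every layer thus contributes a fixed positive amount to the last sum, a contradiction.
\end{proof}

\begin{rem}
The same rotation shows that the exponent $2n+2$ cannot be lowered. For $\alpha>\frac12$, the closed form $(1-z_1)^{-\alpha}d\bar z_2$ belongs to $L^p(\B)$ whenever $p<\frac{n+1}\alpha$. Under rotation of $z_2$, every primitive has the component $\bar z_2(1-z_1)^{-\alpha}$ at frequency $-1$, and this function is unbounded.
\end{rem}

\begin{thebibliography}{CSW11}

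\bibitem[AC00]{AC00} M.~Andersson and H.~Carlsson, Estimates of solutions of the $H^p$ and BMOA corona problem, \emph{Math. Ann.} 316 (2000).

\bibitem[Ama13]{Ama13} E.~Amar, Estimates $L^r$--$L^s$ for solutions of the $\db$ equation in strictly pseudo convex domains in $\C^n$, arXiv:1312.7136.

\bibitem[Ars26a]{Ars26a} D.~Ars\'enio, The trace-free Beurling--Ahlfors transform and the Bourgain--Brezis problem for Hodge systems, arXiv:2608.04237.

\bibitem[Ars26b]{Ars26b} D.~Ars\'enio, Bourgain--Brezis selection maps for Hodge systems in Besov and Triebel--Lizorkin spaces, arXiv:2609.33876.

\bibitem[BA82]{BA82} B.~Berndtsson and M.~Andersson, Henkin--Ramirez formulas with weight factors, \emph{Ann. Inst. Fourier} 32 (1982).

\bibitem[BB03]{BB03} J.~Bourgain and H.~Brezis, On the equation $\operatorname{div}Y=f$ and application to control of phases, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[BB07]{BB07} J.~Bourgain and H.~Brezis, New estimates for elliptic equations and Hodge type systems, \emph{J. Eur. Math. Soc.} 9 (2007).

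\bibitem[Ber87]{Ber87} B.~Berndtsson, $\db_b$ and Carleson type inequalities, in \emph{Complex Analysis II}, Lecture Notes in Math. 1276, Springer, 1987.

\bibitem[Car62]{Car62} L.~Carleson, Interpolations by bounded analytic functions and the corona problem, \emph{Ann. of Math.} 76 (1962).

\bibitem[CD17]{CD17} Ph.~Charpentier and Y.~Dupain, Weighted and boundary $L^p$ estimates for solutions of the $\db$-equation on lineally convex domains of finite type and applications, arXiv:1704.03762.

\bibitem[Cha80]{Cha80} Ph.~Charpentier, Formules explicites pour les solutions minimales de l'\'equation $\db u=f$ dans la boule et dans le polydisque de $\C^n$, \emph{Ann. Inst. Fourier} 30 (1980).

\bibitem[CR80]{CR80} R.~Coifman and R.~Rochberg, Representation theorems for holomorphic and harmonic functions in $L^p$, \emph{Ast\'erisque} 77 (1980).

\bibitem[CSW11]{CSW11} \c S.~Costea, E.~Sawyer, and B.~Wick, The corona theorem for the Drury--Arveson Hardy space and other holomorphic Besov--Sobolev spaces on the unit ball in $\C^n$, \emph{Anal. PDE} 4 (2011).

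\bibitem[For76]{For76} J.~E.~Forn\ae ss, Embedding strictly pseudoconvex domains in convex domains, \emph{Amer. J. Math.} 98 (1976).

\bibitem[Kra76]{Kra76} S.~G.~Krantz, Optimal Lipschitz and $L^p$ regularity for the equation $\db u=f$ on strongly pseudo-convex domains, \emph{Math. Ann.} 219 (1976).

\bibitem[McD79]{McD79} G.~McDonald, The maximal ideal space of $H^\infty+C$ on the ball in $\C^n$, \emph{Canad. J. Math.} 31 (1979).

\bibitem[Nic90]{Nic90} A.~Nicolau, The corona property for bounded analytic functions in some Besov spaces, \emph{Proc. Amer. Math. Soc.} 110 (1990).

\bibitem[PK82]{PK82} V.~V.~Peller and S.~V.~Khrushchev, Hankel operators, best approximations, and stationary Gaussian processes, \emph{Russian Math. Surveys} 37 (1982).

\bibitem[Rud80]{Rud80} W.~Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.

\bibitem[Sio58]{Sio58} M.~Sion, On general minimax theorems, \emph{Pacific J. Math.} 8 (1958).

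\bibitem[Sto24]{Sto24} D.~Stolyarov, Fractional integration of summable functions: Maz'ya's $\Phi$-inequalities, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (2024).

\bibitem[SW83]{SW83} C.~Sundberg and T.~Wolff, Interpolating sequences for $QA_B$, \emph{Trans. Amer. Math. Soc.} 276 (1983).

\bibitem[VS13]{VS13} J.~Van Schaftingen, Limiting Sobolev inequalities for vector fields and canceling linear differential operators, \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem[WY14]{WY14} Y.~Wang and P.-L.~Yung, A subelliptic Bourgain--Brezis inequality, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem[Xin26]{Xin26} Xu Xing, The $H^p$-corona theorem on bounded pseudoconvex domains with $C^2$ boundary, arXiv:2611.30323.

\bibitem[Zhu05]{Zhu05} K.~Zhu, \emph{Spaces of Holomorphic Functions in the Unit Ball}, Springer, 2005.

\end{thebibliography}

\end{document}
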